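\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Dcris}{D_{\mathrm{cris}}}
\newcommand{\Drig}{D_{\mathrm{rig}}}
\newcommand{\ab}{\lvert\cdot\rvert}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\tor}{\mathrm{tor}}
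\newcommand{\mn}{\mathrm{min}}

\title{$p$-adic rigidity and the Bloch--Kato conjecture without polarisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\pi$ be a regular algebraic cuspidal representation of $\GL_n$ over an imaginary quadratic field which is not conjugate self-dual. Assuming a gap in its weights, irreducibility of its $p$-adic Galois representation and some local conditions, we prove that the vanishing of its central $L$-value forces the Bloch--Kato Selmer group to be nonzero. The theorem applies to Bianchi modular forms of even weight at least four that are not base changes. It follows from two statements about a Saito--Kurokawa point for $\mathrm{U}(n+1,n+1)$: the point is $p$-adically rigid if the Selmer group vanishes, and it deforms if the $L$-value vanishes.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

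\subsection{Eigenvarieties and Selmer groups}
Let $V$ be a geometric $p$-adic Galois representation of weight $-1$. The Bloch--Kato conjecture predicts that $H^1_f(K,V)\neq0$ whenever the central $L$-value of $V$ vanishes. One way to construct a Selmer class is to deform a nontempered automorphic form in a cuspidal $p$-adic family. Skinner--Urban \cite{SU06a} and Bella\"iche--Chenevier \cite{BC04,BC09} did this when the root number is $-1$. Skinner and Urban \cite{SU06b} then treated conjugate self-dual representations of either sign by means of Eisenstein series. Wan \cite{Wan19} used Iwasawa theory to handle twists of such representations by arbitrary Hecke characters, in the ordinary and residually irreducible case. For Hecke characters of imaginary quadratic fields there is the work of Rubin \cite{Rub91}.

The same mechanism can obstruct deformation. Following Bella\"iche's work on $\mathrm U(2,1)$, Clare-Hunt \cite{CH26} deduced from Kato's vanishing theorem that certain noncuspidal Saito--Kurokawa points for $\mathrm{GSp}_4$ are $p$-adically rigid. This suggests that the rigidity of such a point is governed by a central $L$-value.

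In all of these results $V$ is polarised, at least up to a character twist. We treat representations with no polarisation. The simplest examples come from Bianchi modular forms that are neither CM nor twists of base changes. To our knowledge the implication above was not known for them.

\subsection{Central values without polarisation}
Let $K$ be an imaginary quadratic field with complex conjugation $c$, and let $p$ be a prime that splits in $K$. Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n(\A_K)$ with archimedean parameter
\[
z\longmapsto\mathrm{diag}\bigl((z/\bar z)^{a_1},\dots,(z/\bar z)^{a_n}\bigr),\qquad a_i\in\tfrac12+\Z\ \text{distinct}.
\]
Let $V$ be the $p$-adic representation of $G_K$ attached to $\pi\ab^{1/2}$, so that $L(V,0)$ corresponds to $L(\frac12,\pi)$. We consider the following hypotheses.
\begin{itemize}
\item[(Gap)] No $a_i$ equals $\pm\frac12$.
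\item[(Irr)] $V$ is irreducible.
\item[(Unr)] For $v\mid p$, $\pi_v$ is unramified. If $n\ge4$, its Satake parameters are distinct.
\item[(St)] For $v\nmid p$, $H^0(K_v,V)=H^0(K_v,V^\vee(1))=0$.
\end{itemize}

\begin{thm}\label{thm:main}
Suppose that $\pi\not\simeq\pi^{c,\vee}$ and that \textup{(Gap)}, \textup{(Irr)}, \textup{(Unr)} and \textup{(St)} hold. If $L(\frac12,\pi)=0$, then $H^1_f(K,V)\ne0$.
\end{thm}

No assumption is made on the residual representation, on the slopes at $p$, or on a root number. Condition (Gap) is also imposed in \cite{SU06b,Wan19}. Conditions (Irr) and (St) are expected always to hold. The first is automatic for $n\le2$. The second is automatic unless some $\pi_v$ has an untwisted Steinberg representation of even degree among its square-integrable factors (Lemma~\ref{lem:V}).

\begin{cor}\label{cor:bianchi}
Let $\pi\not\simeq\pi^c$ be the representation of $\mathrm{PGL}_2(\A_K)$ generated by a Bianchi newform of even weight $k\ge4$. Suppose that no $\pi_v$ is the untwisted Steinberg representation, and let $p$ be any split prime coprime to the level. If $L(\frac12,\pi)=0$, then $H^1_f(K,V)\neq0$. In level one, $H^1_f(K,V)\ne0$ for every such $\pi$ and every split $p$.
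\end{cor}

\begin{rem}
Condition (Gap) excludes weight two, so we prove nothing about $L(E/K,1)$ for an elliptic curve $E$. We also obtain only one Selmer class, whatever the order of vanishing. The restriction on $K$ comes from the use of $H^1_f(K,\Q_p(1))=0$.
\end{rem}

\subsection{Saito--Kurokawa points}
Put $V^\theta=V^{c,\vee}(1)$ and let $\epsilon$ be the cyclotomic character. In \S\ref{s:eis} we attach to $\pi$ an antiordinary point $x_\pi$ for $\mathrm U(n+1,n+1)$, with Galois representation
\[
1\oplus\epsilon\oplus V\oplus V^\theta .
\]
It is an analogue of the points of \cite{CH26}, with $V\oplus V^\theta$ in place of the representation of a modular form. We call it \emph{rigid} if it lies on no cuspidal $p$-adic family (Definition~\ref{def:family}). Theorem~\ref{thm:main} is the combination of the two parts of the next result.

\begin{thm}\label{thm:two}
Keep the hypotheses of Theorem~\ref{thm:main} on $\pi$.
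\begin{enumerate}
\item[(i)] If $H^1_f(K,V)=0$, then $x_\pi$ is rigid.
\item[(ii)] If $L(\frac12,\pi)=0$, then $x_\pi$ is not rigid.
\end{enumerate}
\end{thm}

The Bloch--Kato conjecture therefore predicts that $x_\pi$ is rigid exactly when $L(\frac12,\pi)\neq0$.

\subsection{Method of proof}
Part (i) adapts the lattice argument of \cite{BC04,BC09}. We control monodromy away from $p$ by refining at the bad primes as well as at $p$. Jacquet modules are used for a similar purpose by Mundy \cite{Mun26}.

For (ii) we start from the observation of Skinner and Urban \cite{SU06b} that a central zero cancels the pole of $\zeta$ in the constant term of an Eisenstein series. As in \cite{HLTT16,Sch15}, we place $\pi$ on a Levi subgroup of a unitary group. However, we need $V$ and $V^\theta$ to have the same weight, so their Hodge--Tate weights coincide. The resulting Eisenstein series has singular infinitesimal character and is not holomorphic. We show that it defines a class in coherent cohomology of degree $n(n+1)/2$.

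Boxer and Pilloni \cite{BP21} showed that \emph{interior} coherent classes deform, but ours is not interior. The main new step is that it becomes interior $p$-adically. Their theory decomposes coherent cohomology into local cohomologies indexed by Schubert cells. We compute the boundary of each local cohomology. For a suitable refinement, the boundary contributes to $x_\pi$ only on cells that are too large, or in degrees that are too small, to account for the Eisenstein class.

\subsection{Structure of the paper}
In \S\ref{s:prelim} we collect facts on local and Galois representations. In \S\ref{s:fam} we define families and construct them from interior classes. Rigidity is proved in \S\ref{s:rig}. The boundary is computed in \S\ref{s:bdry}, and the Eisenstein class is constructed in \S\ref{s:eis}. The main results are proved in \S\ref{s:def}.

\section{Preliminaries}\label{s:prelim}

Fix $K\subset\C$ and an isomorphism $\overline\Q_p\simeq\C$. These determine a place $\fp\mid p$. Artin maps send uniformisers to geometric Frobenii. Thus $\epsilon$ corresponds to the id\`elic norm $\ab$ of $K$, and we give it Hodge--Tate weight $-1$. We write $\sigma^\theta=\sigma^{c,\vee}$ for automorphic representations and $W^\theta=W^{c,\vee}(1)$ for Galois representations.

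\subsection{Unitary groups}
Let $G_m$ be the similitude group of the split skew-Hermitian space $K^{2m}$, with antidiagonal form and basis $e_1,\dots,e_{2m}$. Let $U_m\subset G_m$ be the unitary group, and put $G_0=\mathbb G_m$ and $H_r=\mathrm{Res}_{K/\Q}\GL_r$. The stabiliser $P_r$ of $\langle e_1,\dots,e_r\rangle$ has unipotent radical $N_r$ and Levi subgroup $H_r\times G_{m-r}$. Here $H_r\subset U_m$, and $G_{m-r}$ acts on $\langle e_1,\dots,e_r\rangle$ by its similitude.

We write $\sigma\rtimes\tau$ for the unnormalised induction from $P_r$ of $\sigma\ab^{m-r/2}\otimes\tau$. Its restriction to $U_m$ is the normalised induction. If $\ell=v\bar v$ splits, then $U_m(\Q_\ell)=\GL_{2m}(K_v)$, and we write $\Pi_v$ for the restriction of $\Pi_\ell$ to this group. In this notation $(\sigma\rtimes\tau)_v=\sigma_v\times\tau_v\times\sigma_{\bar v}^\vee$.

\subsection{Local representation theory}
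A \emph{leading exponent} of a representation of $G_m(\Q_\ell)$ or $U_m(\Q_\ell)$ is a character $\prod_{v\mid\ell}\chi_v$ of $H_1(\Q_\ell)$ occurring in its normalised Jacquet module for $P_1$. For $\GL_r(K_v)$ we use the parabolic of type $(1,r-1)$ in the same way.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(i)] The leading exponents of a unitary generic representation of $\GL_r(K_v)$ have real part $>-\frac12$. Its cuspidal support contains $\ab^{\pm1/2}$ only if it has an untwisted Steinberg representation of even degree as a square-integrable factor.
\item[(ii)] Let $\sigma$ be a unitary generic representation of $H_r(\Q_\ell)$. If $\ab^{-1/2}$ is a leading exponent of $\sigma\rtimes\tau$, then it is a leading exponent of $\tau$.
\item[(iii)] If $\prod\chi_v$ is a leading exponent of an irreducible tempered representation of $U_m(\Q_\ell)$, then $\chi_v$ is a subrepresentation of its Weil--Deligne parameter over $K_v$.
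\end{enumerate}
\end{lemma}
\begin{proof}
A unitary generic representation has the form
\begin{equation}\label{eq:JS}
\delta_1\ab^{e_1}\times\dots\times\delta_k\ab^{e_k},\qquad \delta_i\text{ square-integrable},\quad |e_i|<\tfrac12 .
\end{equation}
A leading exponent comes from a factor $\delta_i=\mathrm{St}_d\otimes\mu$ with $\mu$ a unitary character, and equals $\mu\ab^{e_i+(d-1)/2}$. This gives (i). Part (ii) follows from the geometric lemma, by applying (i) to $\sigma$ and $\sigma^\theta$.

The character $\mu\ab^{(d-1)/2}$ is the kernel of monodromy on the parameter of $\mathrm{St}_d\otimes\mu$. This gives (iii) for split $\ell$. For nonsplit $\ell$ we use that Jacquet modules commute with twisted endoscopic transfer (\cite{Moe07}, \cite[\S6]{Xu17}, \cite[Appendix C]{AGI24}). The $\chi_v$-part of the Jacquet module of the stable character of the packet is effective and nonzero, so its transfer is nonzero. Hence $\chi_v$ is a leading exponent of the base change to $\GL_{2m}(K_v)$, and the previous argument applies.
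\end{proof}

\subsection{Galois representations}
Let $\Pi$ be an irreducible admissible representation of $H_r(\A_f)$ or $G_m(\A_f^p)$. We write $\rho_\Pi$ for the continuous semisimple representation of $G_K$, if there is one, that corresponds to $\Pi_v\ab^{1/2}$ at almost all split places $v$. We use the following results.

\begin{itemize}
\item[(G1)] Let $\sigma$ be a cuspidal representation of $\GL_r(\A_K)$ whose infinitesimal character at each embedding consists of distinct elements $b_i\in\frac12+\Z$. Then $\rho_\sigma$ exists \cite{HLTT16,Sch15}. It is de Rham with Hodge--Tate weights $-b_i-\frac12$, and at every finite place its Weil--Deligne representation agrees with that of $\sigma_v\ab^{1/2}$ up to semisimplification (\cite{Var24}, \cite[Theorem~1.2.1]{AHTW26}).
\item[(G2)] Let $\Pi$ be a cuspidal representation of $U_m(\A)$ with $\Pi_\infty$ a discrete series whose Harish-Chandra parameter has no two entries differing by $1$. Then $\Pi$ has a generic parameter \cite{Mok15}. By \cite{Car12,Car14} it is tempered everywhere, and $\rho_\Pi$ is de Rham with the weights given by the same rule. Moreover $\rho_\Pi$ is pure of weight $-1$ and satisfies local--global compatibility, including monodromy, at all finite places.
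\end{itemize}
The classification of \cite{Mok15} is now unconditional, by \cite{AGI24,HD26}.

\subsection{Bloch--Kato theory}
Let $\pi$ and $V=\rho_\pi$ be as in the introduction, so that $V^\theta=\rho_{\pi^\theta}$.

\begin{lemma}\label{lem:V}
\begin{enumerate}
\item[(i)] If $\pi_v$ is unramified for $v\mid p$, then $\Dcris(V|_{G_{K_v}})^{\varphi=1}=0$ for $v\mid p$, and likewise for $V^\theta$. In this case $\dim H^1_f(K,V)=\dim H^1_f(K,V^\theta)$.
\item[(ii)] Condition \textup{(St)} holds at $v$ unless $\pi_v$ has an untwisted Steinberg representation of even degree as a square-integrable factor.
\item[(iii)] If $n=2$, then $V$ is irreducible.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion of (i), and (ii), follow from (G1) and Lemma~\ref{lem:local}(i). In the situation of (i), $V$ and $V^\vee(1)$ therefore have no $G_K$-invariants. Global duality \cite[II.2.2]{FPR94} gives
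\[
\dim H^1_f(K,V)-\dim H^1_f(K,V^\vee(1))=\sum_{v\mid p}\dim D_{\mathrm{dR}}(V|_{G_{K_v}})/\mathrm{Fil}^0-n .
\]
The Hodge--Tate weights at the two places are $-a_i-\frac12$ and $a_i-\frac12$. Exactly one of these is negative for each $i$, so the right side is zero. Conjugation by $c$ identifies $H^1_f(K,V^\vee(1))$ with $H^1_f(K,V^\theta)$.

In (iii), a reducible $V$ would be a sum of de Rham characters. Then $\pi$ would agree almost everywhere with a sum of two Hecke characters, contradicting \cite{JS81}.
\end{proof}

\section{$p$-adic families}\label{s:fam}

\subsection{Saito--Kurokawa points}
Let $S$ be a finite set of primes containing $p$ and the primes ramified in $K$. A \emph{point} for $G_m$ is a pair $x=(\Pi,\phi)$. Here $\Pi$ is an irreducible admissible representation of $G_m(\A_f^p)$, and $\phi=(\phi_1,\dots,\phi_{2m})$ is an unramified character of the diagonal torus of $U_m(\Q_p)=\GL_{2m}(K_\fp)$.

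\begin{defn}\label{def:SK}
The point $x$ is an \emph{antiordinary Saito--Kurokawa (SK) point} if:
\begin{enumerate}
\item[(a)] $\Pi$ is unramified outside $S$, and $\rho_\Pi=1\oplus\epsilon\oplus W$ for some $W$;
\item[(b)] $\phi_1=\ab^{-1/2}$ and $\phi_{2m}=\ab^{1/2}$;
\item[(c)] $\ab^{-1/2}$ is a leading exponent of $\Pi_\ell$ for every $\ell\in S\setminus\{p\}$.
\end{enumerate}
\end{defn}

\begin{defn}\label{def:family}
A \emph{cuspidal family} through an antiordinary SK point $x$ consists of a smooth connected affinoid curve $\cY$, a point $y\in\cY$, a subset $Z\subset\cY$ accumulating at $y$, a continuous pseudocharacter $T:G_{K,S}\to\cO(\cY)$, and continuous characters $\delta_v:K_v^\times\to\cO(\cY)^\times$ for $v$ above $S$. We require the following.
\begin{enumerate}
\item[(F1)] $T_y=\mathrm{tr}\,\rho_\Pi$. The character $\delta_{v,y}$ is trivial if $v\nmid p$, and of the form $u\mapsto u^k$ with $k\in\Z$ if $v\mid p$.
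\item[(F2)] For $z\in Z$, $T_z$ is the trace of the Galois representation $\rho_z$ of a cuspidal representation as in (G2).
\item[(F3)] For $z\in Z$ and $v\nmid p$, $\delta_{v,z}$ is a subrepresentation of $\rho_z|_{W_{K_v}}$. For $v\mid p$, there is a nonzero map of $(\varphi,\Gamma)$-modules $\mathcal R(\delta_{v,z})\to\Drig(\rho_z|_{G_{K_v}})$.
\end{enumerate}
We call $x$ \emph{rigid} if there is no such family.
\end{defn}

Condition (F3) plays the role of the Kisin property and the monodromy condition of \cite{CH26}. We shall verify it for the families that we construct.

\subsection{Higher Coleman theory}
Let $X$ be the Shimura variety of $G_m$ at a neat level. Let $X^\tor$ be a smooth toroidal compactification with boundary $D$, and let $\xi:X^\tor\to X^\mn$ be the map to the minimal compactification.

Let $Q_h$ be the stabiliser of the Hodge filtration at a point $h$ of the Hermitian domain. Then $Q_h\cap P_{m,\C}$ is a Levi subgroup of both parabolics. This identifies the Levi quotient of $Q_h$ with $(H_m\times G_0)_\C$. An algebraic representation $E$ of the latter group thus defines an automorphic vector bundle, and $\cE$ denotes its canonical extension to $X^\tor$.

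Now take level $\Iw$ at $p$, the Iwahori subgroup attached to the upper triangular Borel $B$. The Hodge--Tate period map takes values in the Grassmannian of $m$-planes in $K_\fp^{2m}$. The Schubert cells are indexed by the $m$-element subsets $J\subset\{1,\dots,2m\}$, which record the jumps of the intersection of a plane with the standard flag. The cell $J$ has dimension
\[
d(J)=\#\{(k,i): k<i,\ k\notin J,\ i\in J\}.
\]
Let $X_J$ be the locally closed subset of the adic space $X^\mn$ consisting of the points whose maximal generisation has period reducing into the cell $J$.

For dominant $t$, the operators $U_t=[\Iw\,t\,\Iw]$ act on cohomology with support in $\xi^{-1}X_J$. Take the coefficients $\cE(-D)$, $\cE$ and $\cE|_D$, pass to the sum of the generalised eigenspaces with nonzero eigenvalues, and take the colimit over tame levels. We denote the results by
\[
H^i_{J,c}(E),\qquad H^i_J(E),\qquad H^i_{J,\partial}(E).
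\]
The first two are the finite slope ``$+$'' cohomologies of \cite{BP21}. Write $\overline H^i_J(E)$ for the image of the first in the second. A point $(\Pi,\phi)$ is a \emph{constituent} of one of these spaces if $\Pi$ is a subquotient of the generalised eigenspace with eigenvalues $(\delta_B^{-1/2}\phi)(t)$, for $t\in U_m(\Q_p)$. In classical cohomology this normalisation makes $\phi$ an exponent of the normalised Jacquet module.

\begin{thm}[{\cite[Theorem 1.2.1, \S\S1.3--1.4, \S\S5--6]{BP21}}]\label{thm:BP}
Let $E$ be irreducible.
\begin{enumerate}
\item[(1)] There is a Hecke-equivariant spectral sequence from the $H^i_J(E)$ to the classical cohomology $H^i(X^\tor,\cE)$ at Iwahori level.
\item[(2)] $H^i_J(E)=0$ for $i<d(J)$, and $H^i_{J,c}(E)=0$ for $i>d(J)$.
\item[(3)] For every $p$-adic weight $\nu'$ there are locally analytic versions $H^i_{J,\mathrm{an}}(\nu')$ and $H^i_{J,\mathrm{an},c}(\nu')$, which also satisfy \textup{(2)}. The pair $(J,E)$ determines an algebraic weight $\nu$ and compatible maps $H^i_J(E)\to H^i_{J,\mathrm{an}}(\nu)$ and $H^i_{J,c}(E)\to H^i_{J,\mathrm{an},c}(\nu)$. These are Hecke-equivariant once $U_t$ is multiplied by $\nu(t)$. The first is the edge map of a first quadrant (BGG) spectral sequence whose term $E_1^{a,b}$ is a sum of groups $H^b_{J,\mathrm{an}}(\nu')$.
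\item[(4)] Fix a tame level and a slope bound. Locally on weight space, the bounded slope parts of the analytic cohomologies are computed by perfect complexes, compatibly with specialisation.
\item[(5)] Let $\nu'$ be dominant algebraic and far enough from the walls, in terms of the slope bound. Then the bounded slope parts of the analytic cohomologies agree with those of classical coherent cohomology with infinitesimal character $\nu'+\rho$.
\end{enumerate}
\end{thm}

\subsection{Interior classes deform}
The next proposition is the argument of \cite{BP21} for interior classes, with the local conditions recorded.

\begin{prop}\label{prop:interior}
If $x=(\Pi,\phi)$ is a constituent of $\overline H^i_J(E)$, then $\rho_\Pi$ exists. If moreover $x$ is an antiordinary SK point, then $x$ is not rigid.
\end{prop}
\begin{proof}
By (2) we have $i=d:=d(J)$. Choose a tame level at which $\Pi$ has invariants, hyperspecial outside $S$. For the first assertion we may enlarge $S$ to make this possible. If the level is not neat, we take invariants from a neat normal subgroup. Let $\mathbb T$ be generated by the $U_t$ and the spherical Hecke operators at split primes outside $S$.

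If $x$ is an antiordinary SK point, we choose the level at $\ell\in S\setminus\{p\}$ to contain $H_1(\Z_\ell)$ and to have an Iwahori factorisation for $P_1$. We then adjoin to $\mathbb T$ the commuting operators $U_v$, for $v\mid\ell$, given by uniformisers in $H_1(\Q_\ell)$. By Casselman's canonical lifting \cite[\S4]{Cas95}, their systems of nonzero eigenvalues give unramified leading exponents. For a small enough level, $\ab^{-1/2}$ arises in this way for $\Pi_\ell$. In either case $x$ gives a system of eigenvalues for $\mathbb T$.

By (2) and (3), the map $H^d_J(E)\to H^d_{J,\mathrm{an}}(\nu)$ is injective. So this system occurs in the interior analytic cohomology of weight $\nu$. Let $\lambda$ be strictly dominant, and let $\mathcal U$ be a small closed disc about $\nu$ in the line of weights $\nu+k\lambda$. Let $C_c\to C$ be the perfect complexes over $\cO(\mathcal U)$ given by (4), for a slope bound large enough to include $x$. Put
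\[
M=\mathrm{im}\bigl(H^d(C_c)\to H^d(C)\bigr).
\]
The fibres of $C$ have no cohomology below degree $d$, so $H^d(C)$ is torsion-free and $M$ is free. The fibres of $C_c$ have none above degree $d$, so $H^d(C_c)$ commutes with specialisation. Thus each fibre of $M$ surjects onto the bounded slope interior cohomology at that weight. This surjection is bijective at all but finitely many weights.

Let $\cY$ be the normalisation of an irreducible component, through our system of eigenvalues, of the spectrum of $\mathbb T\otimes\cO(\mathcal U)$ acting on $M$. It is finite and flat over $\mathcal U$. Let $y\in\cY$ lie above our system, and let $Z$ be the set of points above large positive integers $k$. Then $Z$ accumulates at $y$.

By (5), and after discarding finitely many, the points of $Z$ occur in classical interior cohomology of very regular weight. They therefore come from cuspidal representations that are discrete series at infinity \cite{Har90}. Restricting to $U_m$ gives representations $\Pi_z$ as in (G2). After shrinking $\mathcal U$, the traces of the $\rho_z$ interpolate to a continuous pseudocharacter $T$, by \cite[Proposition 7.1.1]{Che04}. Its value at $y$ gives $\rho_\Pi$.

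It remains to define the $\delta_v$. For $v\nmid p$, the eigenvalue of $U_v$ gives an unramified analytic character $\chi_v$ that interpolates leading exponents. Put $\delta_v=\chi_v\ab^{1/2}$. Then $\delta_{v,y}=1$, and (F3) follows from Lemma~\ref{lem:local}(iii) and (G2).

At $p$, the $U_t$ define an analytic character of the diagonal torus, with value $\nu_z\delta_B^{-1/2}\phi_z$ at $z\in Z$. Let $\delta_\fp$ be its first coordinate multiplied by $(u|u|)^m$. Then
\[
\delta_{\fp,z}(u)=u^{\nu_{z,1}+m}\,\phi_{z,1}(u)\,|u|^{1/2}.
\]
The same formula holds at $y$, so $\delta_{\fp,y}$ is algebraic. By Lemma~\ref{lem:local}(iii) and (G2), $\phi_{z,1}(p)p^{-1/2}$ is an eigenvalue of $\varphi$ on $\Dcris(\rho_z|_{G_{K_\fp}})$. The smallest Hodge--Tate weight there is $-\nu_{z,1}-m$. An eigenvector therefore gives the map required in (F3), cf.\ \cite[\S2.4]{BC09}. At $\bar\fp$ we use the inverse of the last coordinate in the same way.
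\end{proof}

\section{Rigidity}\label{s:rig}

\begin{thm}\label{thm:rigid}
Let $x$ be an antiordinary SK point with Galois representation $1\oplus\epsilon\oplus W$. Suppose that $H^0(K_v,W)=0$ for all $v\nmid p$ above $S$, and that $\Dcris(W|_{G_{K_v}})^{\varphi=1}=0$ for $v\mid p$. If $H^1_f(K,W)=0$, then $x$ is rigid. In particular, every antiordinary SK point for $G_1$ is rigid.
\end{thm}
\begin{proof}
Suppose that there is a cuspidal family through $x$. We may extend scalars, replace $\cY$ by a finite cover, and shrink it around $y$. Then $T$ is the trace of a sum $\bigoplus\rho_i$ of continuous representations on free $\cO(\cY)$-modules, each of which is generically absolutely irreducible (cf.\ \cite[Lemma~7.8.11]{BC09}). We may also assume that the constituents of $\rho_\Pi$ are defined over the residue field at $y$. The hypothesis at $p$ implies that the trivial character occurs exactly once in $\rho_\Pi$. Let $\rho_1$ be the summand whose fibre at $y$ contains it.

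\emph{The rank of $\rho_1$ is at least two.} Otherwise $\rho_{1,z}$ is a de Rham character of weight $-1$ for all $z\in Z$, so its two Hodge--Tate weights have sum $-1$. Sen weights are analytic, so the same holds at $y$. But $\rho_{1,y}$ is trivial.

\emph{A lattice.} The local ring $\cO_y$ is a henselian discrete valuation ring. Let $R$ be the image of $\cO_y[G_{K,S}]$ under $\rho_1$. Choose a primitive idempotent $e\in R$ such that $Re$ is the projective cover of the trivial character. By multiplicity one, $e$ has rank one on $\rho_1$. So $\Lambda=Re$ is a lattice in the generic fibre of $\rho_1$.

The reduction $\overline\Lambda$ has dimension at least two, and its only simple quotient is the trivial character. It therefore has a quotient which is a nonsplit extension
\begin{equation}\label{eq:ext}
0\to Y\to\mathcal X\to1\to0,
\end{equation}
where $Y$ is $\epsilon$ or an irreducible summand of $W$. Shrinking $\cY$ again, we replace $\rho_1$ by a free module with stalk $\Lambda$ at $y$. Put $\mathcal V=\bigoplus\rho_i$. At all but finitely many $z\in Z$ the fibres of the $\rho_i$ are absolutely irreducible, and then $\mathcal V_z\simeq\rho_z$.

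\emph{Local conditions.} Let $v\nmid p$ lie above $S$. Having $\delta_v$ as a subrepresentation is a Zariski closed condition on $\cY$. So (F1) and (F3) give $H^0(K_v,\mathcal V_y)\ne0$. The kernel of $\mathcal V_y\to\mathcal X\to1$ has semisimplification $\epsilon\oplus W$, so it has no $G_{K_v}$-invariants. An invariant vector thus has nonzero image in $1$, and \eqref{eq:ext} splits at $v$.

Let $v\mid p$. The cohomology of the $(\varphi,\Gamma)$-module $\Drig(\mathcal V|_{G_{K_v}})(\delta_v^{-1})$ is a perfect complex in degrees $[0,2]$, compatible with base change \cite[Theorems 4.4.3 and 4.4.5]{KPX14}. So the dimension of $H^0$ of the fibres is upper semicontinuous. By (F3) it is nonzero at $y$. As $\delta_{v,y}$ is algebraic, inverting $t$ gives $\Dcris(\mathcal V_y|_{G_{K_v}})^{\varphi=1}\neq0$. The functor $\Dcris^{\varphi=1}$ is left exact and vanishes on $\epsilon$ and $W$. Hence $\Dcris(\mathcal X|_{G_{K_v}})\to\Dcris(1)$ is surjective, which says that \eqref{eq:ext} lies in $H^1_f(K_v,Y)$.

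The extension is unramified outside $S$, so it is a nonzero element of $H^1_f(K,Y)$. But $H^1_f(K,\Q_p(1))=\cO_K^\times\otimes\Q_p=0$ and $H^1_f(K,W)=0$. This is a contradiction.
\end{proof}

\section{The boundary}\label{s:bdry}

\subsection{Boundary sheaves}
The boundary strata of $X^\mn$ of rank $r$ are Shimura varieties for $G_{m-r}$. Let $\cI_r$ be the ideal of the reduced preimage in $X^\tor$ of the strata of rank at least $r$. Then
\[
\cO(-D)=\cI_1\subset\cI_2\subset\dots\subset\cI_{m+1}=\cO .
\]
Let $\fv_r$ be the nilradical of the standard parabolic subalgebra of $\mathrm{Lie}\,H_{m,\C}$ with Levi $H_r\times H_{m-r}$. It has dimension $2r(m-r)$, and is the isomorphic image of $\mathrm{Lie}(N_{r,\C}\cap Q_h)$ in the Levi quotient of $Q_h$.

Write the irreducible constituents of $H^b(\fv_r,E)$ as $E'\boxtimes E''$, where $E'$ is a representation of $H_{r,\C}$ and $E''$ defines an automorphic bundle for $G_{m-r}$. Let $H^a(S_r,E')$ be the Betti cohomology of the tower of locally symmetric spaces for $H_r$. The following is a local version of the calculation of Harris and Zucker \cite{HZ94}.

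\begin{lemma}\label{lem:sheaf}
In the tower of all levels, $R^i\xi_*(\cE\otimes\cI_{r+1}/\cI_r)$ has a finite $G_m(\A_f)$-stable filtration whose graded pieces are sums of unnormalised inductions
\begin{equation}\label{eq:ind}
\mathrm{Ind}_{P_r(\A_f)}^{G_m(\A_f)}\bigl(H^a(S_r,E')\otimes\xi_*\cE''(-D)\bigr),\qquad E'\boxtimes E''\subset H^b(\fv_r,E),\quad a+b=i .
\end{equation}
\end{lemma}
\begin{proof}
Fix a level in a cofinal system, a smooth cone decomposition without self-intersections, and a stratum $Y$ of rank $r$. We regard sheaves on $Y^\mn$ as sheaves on $X^\mn$ through the finite map $Y^\mn\to X^\mn$.

We recall the structure of $X^\tor$ above $Y$ \cite{Pin90,HZ94,Lan13}. There is a torsor $h:C\to Y$ under an abelian scheme, with an action of a neat arithmetic group $\Gamma\subset\GL_r(K)$. There is also a $\Gamma$-stable decomposition of the cone $\Omega$ of positive definite Hermitian matrices of size $r$. The strata $Z_\gamma$ above $Y$ are indexed by the $\Gamma$-orbits of relatively open cones $\gamma\subset\Omega$. If $\gamma$ has codimension $e$, then $Z_\gamma$ is a torsor over $C$ under a split torus of dimension $e$. The restriction $\cE|_{Z_\gamma}$ is the pullback of a $\Gamma$-equivariant bundle $\cE_C$ on $C$.

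\emph{Step 1: the open stratum.} On a complex fibre of $h$, the bundle $\cE_C$ is the homogeneous bundle given by the nilpotent action of $\fv_r$ on $E$. Expand its Dolbeault complex in Fourier series. The nonconstant terms are acyclic Koszul complexes. So $Rh_*\cE_C$ is computed by translation-invariant forms, that is, by $\bigwedge^\bullet\fv_r^\vee\otimes E$.

The group $\Gamma$ acts on these forms through an algebraic action of $H_r$. By Kostant's theorem, different cohomological degrees have no $H_r$-constituent in common. Thus $Rh_*\cE_C$ is $\Gamma$-equivariantly the sum of its shifted cohomology sheaves, which are the bundles attached to the $H^b(\fv_r,E)$.

\emph{Step 2: the closure of a stratum.} Call a sheaf on $Y^\mn$ \emph{cuspidal} if it is $\xi_*\mathcal F(-D)$ for an automorphic bundle $\mathcal F$. Cuspidal sheaves are torsion-free. The higher direct images of $\mathcal F(-D)$ vanish \cite{LS14}, so the functor from representations to cuspidal sheaves is exact.

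The closure $\overline Z$ of $Z_\gamma$ is a toroidal compactification of $Z_\gamma$. Let $\partial$ be its boundary. After a subdivision, which does not change the direct images of $\cO(-\partial)$, there is a toroidal map $g:\overline Z\to Y^\tor$. The sheaf $R^bg_*\cO$ is the canonical extension of $R^bh_*\cO_C$ (\cite[Theorem~2.15]{Lan12}, \cite[\S1.3.3]{Lan18}). The relative log canonical bundle of $g$ is pulled back from the base, so Grothendieck duality gives
\[
R^{e+b}g_*\cO(-\partial)=(R^bh_*\cO_C)^{\mathrm{can}}(-D).
\]

On $\overline Z$, the universal semi-abelian scheme is an extension of one pulled back from $Y^\tor$ by a split torus. Hence $\cE|_{\overline Z}$ is filtered by pullbacks of automorphic bundles on $Y^\tor$, according to the weights of the split centre of $H_r$. The spectral sequence of this filtration, computing $R\xi_*(\cE|_{\overline Z}(-\partial))$, therefore starts with cuspidal sheaves.

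By Step 1 its differentials over $Y$ are induced by maps of representations. By torsion-freeness the same is true over $Y^\mn$. By exactness, $R^{e+b}\xi_*(\cE|_{\overline Z}(-\partial))$ is filtered by the cuspidal sheaves attached to the weight spaces of $H^b(\fv_r,E)$.

\emph{Step 3: summing over cones.} Filter $\cI_{r+1}/\cI_r$ by the dimension of the strata. The graded pieces are sums of the sheaves $\cO_{\overline Z}(-\partial)$. Consider the resulting spectral sequence over $Y$. Its first differential is that of the cochain complex of the cell decomposition dual to the cones, with coefficients in $R^bh_*\cE_C$. This complex computes the cohomology of $\Gamma$. The higher differentials vanish by Step 1.

Using torsion-freeness and exactness once more, we obtain a filtration of the abutment over $Y^\mn$, indexed by $b$ and by the weight. Its graded pieces are sums of sheaves $H^a(\Gamma,E')\otimes\xi_*\cE''(-D)$. As these are torsion-free, the filtration is determined by its restriction to $Y$, where it is canonical. It is thus independent of the cone decomposition and compatible with Hecke translations.

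Finally, the strata of rank $r$ are indexed by the cosets of the level in
\[
H_r(\Q)\,G_{m-r}(\A_f)\,N_r(\A_f)\backslash G_m(\A_f).
\]
Summing over them assembles the groups $H^a(\Gamma,E')$ into $H^a(S_r,E')$, and gives \eqref{eq:ind}.
\end{proof}

\subsection{Boundary local cohomology}

\begin{prop}\label{prop:bdry}
There is a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to H^i_{J,c}(E)\to H^i_J(E)\to H^i_{J,\partial}(E)\to H^{i+1}_{J,c}(E)\to\cdots .
\end{equation}
Let $(\Pi,\phi)$ be a constituent of $H^i_{J,\partial}(E)$. Then there are integers $r\ge1$ and $a+b+e=i$, a constituent $E'\boxtimes E''$ of $H^b(\fv_r,E)$, an irreducible representation $\sigma$ of $H_r(\A_f)$, and disjoint $r$-element subsets $I,I'\subset\{1,\dots,2m\}$ with the following properties. Write $J''$ and $\phi''$ for the results of deleting the indices in $I\cup I'$ from $J$ and $\phi$.
\begin{enumerate}
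\item[(1)] $I\subset J$ and $I'\cap J=\emptyset$.
\item[(2)] $(\phi_k)_{k\in I}$ and $(\phi_k)_{k\in I'}$ are the cuspidal supports of $\sigma_\fp$ and $\sigma_{\bar\fp}^\vee$.
\item[(3)] $\Pi$ is a subquotient of $\sigma^p\rtimes\tau$, for a constituent $(\tau,\phi'')$ of $H^e_{J'',c}(E'')$.
\item[(4)] $\sigma\ab^{m-r/2}$ is a constituent of $H^a(S_r,E')$. At each embedding, the infinitesimal character of $E'^\vee\ab^{r/2-m}$ is a subset of that of $E^\vee\ab^{-m/2}$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:sheaf}, GAGA and the Leray spectral sequence, the local cohomology of $\cE|_D$ is a successive extension of complexes $R\Gamma_{X_J}(X^\mn,\mathcal H)[-a-b]$, with $\mathcal H$ as in \eqref{eq:ind}.

At Iwahori level $\mathcal H=\bigoplus_u\mathcal H_u$, where $u$ runs over the minimal length permutations representing $P_r(\Q_p)\backslash G_m(\Q_p)/\Iw$. Such a $u$ is determined by
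\[
I=u^{-1}\{1,\dots,r\},\qquad I'=u^{-1}\{2m-r+1,\dots,2m\}.
\]
The summand $\mathcal H_u$ lives on minimal compactifications for $G_{m-r}$ of Iwahori level.

\emph{Supports.} At a boundary point, the Hodge--Tate subspace contains the Tate module of the toric part. It is contained in the Tate module of the Raynaud extension, and it induces the Hodge--Tate subspace of the abelian part (cf.\ \cite[\S III.3]{Sch15}, \cite[\S4]{CS24}). On the component indexed by $u$, the period is therefore $\langle e_k:k\in I\rangle\oplus\mathcal P''$, up to $\Iw$. Here $\mathcal P''\subset\langle e_k:k\notin I\cup I'\rangle$ is the period for $G_{m-r}$. So this component meets $X_J$ only if (1) holds. In that case the intersection is the set $X_{J''}$ for $G_{m-r}$.

\emph{Hecke operators.} Let $N$ be the unipotent radical of $B$. View sections of $\mathcal H$ as functions $f$ on $G_m(\Q_p)$. Then
\[
(U_tf)(u)=\sum_{n\in t^{-1}N(\Z_p)t/N(\Z_p)}f(utn).
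\]
Each $utn$ lies in $P_ruB$, hence in $P_ru'\Iw$ for some $u'\le u$. So $U_t$ is triangular for the Bruhat order.

The terms with $u'=u$ are those represented by $n\in N\cap u^{-1}P_ru$. As $N_r$ acts trivially on the inducing sheaf, their sum is the Iwahori operator of $utu^{-1}$ for the Levi subgroup, multiplied by an index. This is the usual calculation in the geometric lemma \cite[\S6]{Cas95}, and the index accounts for the modulus characters.

The graded piece indexed by $u$ is thus induced, away from $p$, from the tensor product of the Iwahori invariants of $H^a(S_r,E')$ with the local cohomology of $\cE''(-D)$ on $X_{J''}$. Its normalised exponents are those of the two factors, placed in the positions prescribed by $u$.

\emph{Finite slope parts.} Fix the tame level, a strictly dominant $t$, and $\lambda\neq0$. By \cite{BP21}, applied to $G_{m-r}$, each cohomology group of each graded piece is the direct sum of a finite-dimensional space on which $U_t-\lambda$ is nilpotent and a space on which it is bijective. The same holds for the local cohomology of $\cE$ and $\cE(-D)$. This property passes to kernels, cokernels and extensions, and taking the nilpotent part is exact. We obtain \eqref{eq:les}, together with (1)--(3) and the first assertion of (4).

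By Kostant's theorem, the infinitesimal character of $E'^\vee\ab^{-(m-r)/2}$ is a subset of that of $E^\vee$. Twisting by $\ab^{-m/2}$ completes the proof.
\end{proof}

By Franke's theorem \cite{Fra98}, the representation $\sigma$ is a subquotient of the finite part of some $\sigma_1\times\dots\times\sigma_k$, with each $\sigma_i$ cuspidal. The infinitesimal characters of the $\sigma_i$ together make up that of $E'^\vee\ab^{r/2-m}$. So (G1) applies to the $\sigma_i$, and $\rho_\sigma=\bigoplus\rho_{\sigma_i}$ exists.

\begin{cor}\label{cor:gal}
Every constituent of $H^i_{J,c}(E)$ has a Galois representation. In Proposition~\ref{prop:bdry} we have $\rho_\Pi=\rho_\sigma\oplus\rho_\tau\oplus\rho_\sigma^\theta$.
\end{cor}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. The second assertion for $m$ follows from the first for $m-r$. By \eqref{eq:les}, a constituent of $H^i_{J,c}(E)$ is a constituent of $H^{i-1}_{J,\partial}(E)$ or of $\overline H^i_J(E)$. In the latter case we apply Proposition~\ref{prop:interior}.
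\end{proof}

\section{The Eisenstein class}\label{s:eis}

From now on $\pi\not\simeq\pi^\theta$ satisfies (Gap), (Irr) and (Unr). Let $S$ consist of $p$ and the primes at which $K$ or $\pi$ ramifies. Put
\[
m=n+1,\qquad j=\tfrac12n(n+1),\qquad I(s,t)=(\ab^s\times\pi\ab^t)\rtimes1,\qquad \mathbf I=I(\tfrac12,0).
\]
Thus $I(s,t)$ is induced from the standard parabolic $Q$ of $G_m$ with Levi subgroup $L=H_1\times H_n\times G_0$.

By (Gap), the sets $\{\frac12,a_1,\dots,a_n\}$ and $\{\frac12,-a_1,\dots,-a_n\}$ each have $m$ elements. So there is an irreducible $E$, trivial on $G_0$, such that $E^\vee\ab^{-m/2}$ has these infinitesimal characters at the two embeddings. Neither set contains $-\frac12$.

\subsection{The point $x_\pi$}
By the geometric lemma, $\ab^{-1/2}$ is a leading exponent of $\mathbf I_\ell$ for every $\ell$. Choose an irreducible subquotient $\Pi$ of $\mathbf I_f^p$ that is unramified outside $S$ and has this leading exponent at each $\ell\in S\setminus\{p\}$.

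Let $\alpha_1,\dots,\alpha_n$ and $\beta_1,\dots,\beta_n$ be the unramified characters in the cuspidal supports of $\pi_\fp$ and $\pi_{\bar\fp}^\vee$. None of them is $\ab^{\pm1/2}$, by Lemma~\ref{lem:local}(i). If $n\ge4$, we use (Unr) to number them so that $\alpha_i=\beta_k$ only if $i=k$. Put
\begin{equation}\label{eq:phi}
\phi=(\ab^{-1/2},\alpha_1,\beta_1,\dots,\alpha_n,\beta_n,\ab^{1/2}),\qquad x_\pi=(\Pi,\phi).
\end{equation}
Then $x_\pi$ is an antiordinary SK point with $W=V\oplus V^\theta$. Since $\mathbf I_p$ is a full unramified principal series, $\phi$ is an exponent of its Jacquet module.

\subsection{Holomorphy}
Let $\mathcal A$ be the space of automorphic forms on $G_m$ with the same central character as $\mathbf I$.

\begin{lemma}\label{lem:holo}
If $L(\frac12,\pi)=0$, then the Eisenstein series attached to $I(s,0)$ are holomorphic at $s=\frac12$. Their values define an equivariant map $\mathrm{Eis}:\mathbf I\to\mathcal A$.
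\end{lemma}
\begin{proof}
The positive roots relative to $L$ are $s-t$, $s+t$, $2s$ and $2t$. The constant terms are sums of intertwining operators $M(w)$. Each $M(w)$ is a product of rank one operators, one for each root inverted by $w$. We examine these near $(s,t)=(\frac12,0)$.

The operator for $2t$ is holomorphic, since $t=0$ lies on the unitary axis. The operator for $2s$ is an operator for $U_1$ and has at most a simple pole along $s=\frac12$, coming from $\zeta(2s)$.

Let $\Sigma$ be a large finite set of places, containing the infinite one. On a given vector, the operator for $s\pm t$ is the product of local operators at the places in $\Sigma$ and the factor
\[
L^\Sigma(s\pm t,\pi')/L^\Sigma(s\pm t+1,\pi'),\qquad\pi'\in\{\pi,\pi^c,\pi^\vee,\pi^\theta\}.
\]
The local operators are holomorphic near $s\pm t=\frac12$, by \eqref{eq:JS} at finite places and temperedness at infinity. The denominator is a convergent Euler product there. The numerator is holomorphic, and vanishes at $\frac12$ because $\pi^\vee=\bar\pi$ and $L(\frac12,\pi)=0$. So this operator is holomorphic and vanishes at $(\frac12,0)$.

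Since $2s=(s-t)+(s+t)$, any $w$ inverting $2s$ also inverts $s-t$ or $s+t$. Hence every $(2s-1)M(w)$ is holomorphic near $(\frac12,0)$, and every $M(w)$ restricted to $t=0$ is holomorphic at $s=\frac12$. The singularities of an Eisenstein series are those of its constant terms \cite[I.4.10, IV.1.9]{MW95}, and the lemma follows.
\end{proof}

\subsection{Cohomology}

\begin{prop}\label{prop:class}
If $L(\frac12,\pi)=0$, then $\mathbf I_f$ embeds in $\varinjlim H^j(X^\tor,\cE)$, where the colimit is over all levels. Consequently $x_\pi$ is a constituent of $H^j_J(E)$ for some $J$ with $d(J)\le j$.
\end{prop}
\begin{proof}
Let $K_h\subset G_m(\R)$ be the stabiliser of $h$ and $\mathfrak q_h=\mathrm{Lie}\,Q_h$. Write $H^*(M)=H^*(\mathfrak q_h,K_h;M\otimes E)$. By Su's theorem \cite{Su18}, coherent cohomology is computed by this functor applied to the space of all automorphic forms. The part with the central character of $\mathbf I$ is the direct summand $H^*(\mathcal A)$.

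Let $\mathfrak a$ be the Lie algebra of the split centre of $L$ modulo that of $G_m$. Define $\widetilde{\mathbf I}$ in the same way as $\mathbf I$, but with the inducing representation tensored with the polynomial functions $\C[\mathfrak a]$. Take the constant term along $Q$, and project to the cuspidal datum $\ab^{1/2}\otimes\pi$. This gives an equivariant map $\mathcal A\to\widetilde{\mathbf I}$. As $\pi\not\simeq\pi^\theta$, no $w\ne1$ fixes this datum. So the composite $\mathbf I\to\mathcal A\to\widetilde{\mathbf I}$ is the natural inclusion. It suffices to show that $H^j(\mathbf I_\infty)\to H^j(\widetilde{\mathbf I}_\infty)$ is an isomorphism of nonzero spaces.

Realise the Hermitian domain as the tube domain over $\GL_m(\C)/\mathrm U(m)$. Forms invariant under $N_m(\R)$ have coefficients depending only on the imaginary part. On them, $\bar\partial$ is a constant multiple of the exterior derivative on $\GL_m(\C)/\mathrm U(m)$. Thus, naturally in $\Theta$,
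\[
H^*(\Theta\rtimes1)=H^*\bigl(\mathfrak{gl}_m(\C),\mathrm U(m);\Theta\ab^{m/2}\otimes E\bigr).
\]
We take $\Theta=\ab^{1/2}\times\pi_\infty$ and apply \cite[III.3.3]{BW00}. Exactly one Kostant representative matches the infinitesimal characters. At the first embedding it moves $\frac12$ past the $a_i$ lying on one side of $\frac12$. At the second it moves $\frac12$ past the $-a_i$ lying on the same side. By (Gap), exactly one of $a_i$ and $-a_i$ lies on each side of $\frac12$, so its length is $n$.

Let $\mathsf H^*$ be the $(\mathfrak{sl}_n(\C),\mathrm{SU}(n))$-cohomology of $\pi_\infty$ with its algebraic coefficient system. We obtain
\[
H^*(\mathbf I_\infty)=\mathsf H^{*-n}\otimes H^*(\mathfrak a,\C),\qquad H^*(\widetilde{\mathbf I}_\infty)=\mathsf H^{*-n}\otimes H^*(\mathfrak a,\C[\mathfrak a])=\mathsf H^{*-n}.
\]
The map between them is induced by $\C\subset\C[\mathfrak a]$, so it is an isomorphism in the lowest nonzero degree. For $\mathsf H^*$ that degree is $\frac12n(n-1)$, by \cite[Lemme 3.14]{Clo90}. Since $n+\frac12n(n-1)=j$, the first assertion follows. The second follows from Theorem~\ref{thm:BP}(1) and (2).
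\end{proof}

\section{Deformation of $x_\pi$}\label{s:def}

We now show that the boundary cannot account for the class just constructed.

\begin{prop}\label{prop:key}
If $d(J)\le j$ and $i\ge d(J)$, then $x_\pi$ is not a constituent of $H^i_{J,\partial}(E)$.
\end{prop}
\begin{proof}
Suppose that it is, and take the data of Proposition~\ref{prop:bdry}. By Corollary~\ref{cor:gal},
\[
\rho_\sigma\oplus\rho_\tau\oplus\rho_\sigma^\theta=1\oplus\epsilon\oplus V\oplus V^\theta .
\]
The four summands on the right are irreducible and pairwise nonisomorphic. The involution $\theta$ exchanges the first two, and the last two. So $\rho_\sigma$ contains at most one summand from each pair.

By \cite{JS81}, the cuspidal support of $\sigma$ is the corresponding subset of $\{\ab^{-1/2},\ab^{1/2},\pi,\pi^\theta\}$. It does not contain $\ab^{-1/2}$, by Proposition~\ref{prop:bdry}(4) and the choice of $E$. It is therefore one of
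\[
\{\ab^{1/2}\},\qquad\{\ab^{1/2},\pi'\},\qquad\{\pi'\},\qquad\text{where }\pi'\in\{\pi,\pi^\theta\}.
\]

Let $J^\circ$ be obtained from $J$ by deleting the indices $1$ and $2m$. Counting the pairs that involve these two indices gives
\begin{equation}\label{eq:count}
d(J)=2n+1+d(J^\circ)\qquad\text{if }1\notin J\text{ and }2m\in J .
\end{equation}
If $\ab^{1/2}$ lies in the cuspidal support, then $2m\in I$ and $1\in I'$, by Proposition~\ref{prop:bdry}(2). So \eqref{eq:count} applies, by Proposition~\ref{prop:bdry}(1).

\smallskip
\noindent\emph{Case 1: the support is $\{\ab^{1/2}\}$.} Here $r=1$ and $J''=J^\circ$. We have $a=0$, since the arithmetic groups in $H_1$ are finite, and $b\le\dim\fv_1=2n$. Theorem~\ref{thm:BP}(2) for $G_n$ gives $e\le d(J^\circ)$. Therefore $i\le2n+d(J^\circ)<d(J)$, a contradiction.

\smallskip
\noindent\emph{Case 2: the support contains $\pi'$, and $1\notin J$, $2m\in J$.} If $n\le3$, then $d(J)\ge2n+1>j$, a contradiction. Suppose that $n\ge4$. By Proposition~\ref{prop:bdry}(1) and (2), the characters in the positions $J^\circ$ are either all the $\alpha_k$ or all the $\beta_k$. By our numbering, $J^\circ$ contains exactly one index from each of the $n$ consecutive pairs in \eqref{eq:phi}. Hence $d(J^\circ)\ge\frac12n(n-1)$, and
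\[
d(J)\ge2n+1+\tfrac12n(n-1)>j ,
\]
again a contradiction.

\smallskip
\noindent\emph{Case 3: the remaining possibility.} The support is $\{\pi'\}$, so $r=n$ and $\sigma=\pi'_f$. The set $I\cup I'$ is $\{2,\dots,2m-1\}$, and $J$ contains exactly one of $1$ and $2m$. As we are not in Case 2, it contains $1$. Thus $d(J'')=0$ and $e=0$.

The point $(\tau,\phi'')$ for $G_1$ is unramified outside $S$, with $\rho_\tau=1\oplus\epsilon$ and $\phi''=(\ab^{-1/2},\ab^{1/2})$. By Lemma~\ref{lem:local}(ii), it has leading exponent $\ab^{-1/2}$ at each $\ell\in S\setminus\{p\}$. So it is an antiordinary SK point.

By \eqref{eq:les}, $H^0_{J'',c}(E'')$ injects into $H^0_{J''}(E'')$. The point is therefore interior, and it is not rigid by Proposition~\ref{prop:interior}. This contradicts Theorem~\ref{thm:rigid}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:two} and~\ref{thm:main}]
Suppose that $H^1_f(K,V)=0$. By Lemma~\ref{lem:V}(i), $H^1_f(K,V\oplus V^\theta)=0$. By the same lemma and (St), the representation $V\oplus V^\theta$ satisfies the local hypotheses of Theorem~\ref{thm:rigid}. So $x_\pi$ is rigid.

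Suppose that $L(\frac12,\pi)=0$. By Proposition~\ref{prop:class}, $x_\pi$ is a constituent of some $H^j_J(E)$ with $d(J)\le j$. By Proposition~\ref{prop:key} it is not a constituent of $H^j_{J,\partial}(E)$. By \eqref{eq:les} it is then a constituent of $\overline H^j_J(E)$, and Proposition~\ref{prop:interior} shows that it is not rigid.

This proves Theorem~\ref{thm:two}, and Theorem~\ref{thm:main} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bianchi}]
Here $\{a_1,a_2\}=\{\pm\frac{k-1}2\}$, so (Gap) holds, and $\pi^\theta=\pi^c\not\simeq\pi$. Condition (Unr) holds by the choice of $p$, while (St) and (Irr) follow from Lemma~\ref{lem:V}. So Theorem~\ref{thm:main} applies. In level one, $\pi$ is self-dual with root number equal to its archimedean root number $i^{2(k-1)}=-1$. Hence $L(\frac12,\pi)=0$.
\end{proof}

\end{document}
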